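\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\calO}{\mathcal O}
\newcommand{\calH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}

\title{Normal Macaulayfication of quasi-excellent schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
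\subjclass[2020]{14E15, 13H10, 14B05, 14M05}
\keywords{Macaulayfication, normalisation, quasi-excellent schemes, local cohomology}

\begin{document}

\begin{abstract}
We prove that every reduced quasi-excellent noetherian scheme has a blow-up that is both normal and Cohen--Macaulay, with centre disjoint from the locus where the two properties already hold. The proof first blows up a flag of reduced complete intersections, and then replaces the members of the flag, one at a time, by thin tubes around them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Resolution of singularities of quasi-excellent schemes is known in characteristic zero \cite{Hir,Tem} and in dimension at most three \cite{CP}. Two weaker birational constructions are available in every dimension and characteristic. One is normalisation. The other is \emph{Macaulayfication}, that is, a proper birational morphism from a Cohen--Macaulay scheme. Faltings \cite{Fal} constructed it when the non-Cohen--Macaulay locus has dimension at most one, and Kawasaki \cite{Kaw} for separated schemes of finite type over a ring with a dualising complex. \v{C}esnavi\v{c}ius \cite{Ces} covered all quasi-excellent noetherian schemes and left the Cohen--Macaulay locus unchanged.

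Locally, a Macaulayfication is the blow-up of a product
\begin{equation}\label{eq:product}
(x_1)(x_1,x_2)\cdots(x_1,\dots,x_s),
\end{equation}
where the parameters $x_i$ annihilate certain local cohomology modules. These parameters usually lie deep in the maximal ideal, and the blow-up is then singular along its exceptional divisors. Normalising it may destroy the Cohen--Macaulay property.

\subsection{The problem and the plan.}
The \emph{normal Macaulayfication problem} asks for a single proper birational model with both properties; see for instance \cite{Kov}. Apart from the cases covered by resolution, the closest result known to us is due to Brodmann \cite{Bro}, who obtained a Macaulayfication preserving normality for varieties with finitely many non-Cohen--Macaulay points. We solve the problem for all reduced quasi-excellent noetherian schemes, in three steps.

\medskip\noindent
\begin{tabular}{|l|p{6.2cm}|p{6.2cm}|}
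\hline
& Statement & Method\\ \hline
1) & Over a complete local ring, there is a normal Cohen--Macaulay modification (\S\ref{sect:flags}). & Use one parameter fewer than the dimension in \eqref{eq:product}, so that no exceptional divisor lies over the bad locus.\\ \hline
2) & The modification can be confined to the closed fibre (\S\S\ref{sect:tube}--\ref{sect:local}). & Add a high power of the maximal ideal to the smallest centre, and repeat.\\ \hline
3) & The global theorem holds (\S\ref{sect:global}). & Apply noetherian induction to the image of the bad locus.\\ \hline
\end{tabular}

\subsection{The main result.}

\begin{theorem}\label{th:main}
Let $X$ be a reduced quasi-excellent noetherian scheme, and let $U\subset X$ be the open set of points at which $X$ is normal and Cohen--Macaulay. There is a closed subscheme $Z\subset X$, disjoint from $U$, such that $\Bl_ZX$ is normal and Cohen--Macaulay.
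\end{theorem}

To our knowledge, the existence of a normal Cohen--Macaulay modification is new already for varieties of dimension at least four in characteristic $p$. Even in characteristic zero, Theorem~\ref{th:main} is not a special case of resolution, because a resolution modifies the singular points of $U$.

\subsection{Compactifications and valuations.}

\begin{corollary}\label{cor:comp}
Let $V$ be a normal Cohen--Macaulay scheme, separated and of finite type over a quasi-excellent noetherian scheme $S$. Then $V$ is the complement of an effective Cartier divisor in a normal Cohen--Macaulay scheme proper over $S$.
\end{corollary}

In particular, a smooth variety over any field has a normal Cohen--Macaulay compactification. Likewise, a smooth proper $\mathbb Z[1/n]$-scheme extends to a normal Cohen--Macaulay scheme proper and flat over $\mathbb Z$.

\begin{corollary}\label{cor:val}
Let $R$ be a quasi-excellent domain. Every valuation ring of its fraction field that contains $R$ is a filtered union of normal Cohen--Macaulay $R$-subalgebras of finite type.
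\end{corollary}

\subsection{Conditions on the scheme.}\label{sect:conditions}
Quasi-excellence of $X$ is used only in \S\ref{sect:global}, through two properties; see \cite[\S\S6.11--6.13, 7.8]{EGA}.
\begin{itemize}
\item[(1)] The maps $\calO_{X,x}\to\widehat\calO_{X,x}$ are regular.
\item[(2)] The normal locus and the Cohen--Macaulay locus are open in every reduced $X$-scheme of finite type.
\end{itemize}
We assume neither a dualising complex nor an ample line bundle on $X$, and the residue fields are arbitrary.

\subsection{Novelty and relation to earlier work.}
The new ingredients are the following.
\begin{itemize}
\item Proposition~\ref{prop:criterion} proves that a \emph{normalised} blow-up is Cohen--Macaulay. It does so by applying Kawasaki's theorem simultaneously to all large thickenings of a divisor.
\item Theorem~\ref{th:tube} and Proposition~\ref{prop:shorten} remove the exceptional divisors lying over the good locus, without losing either property.
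\end{itemize}
The remaining ideas have the following sources.

1) The one deep input is Kawasaki's theorem on the blow-up of \eqref{eq:product}, recalled as Theorem~\ref{th:Kaw}. The idea of preserving normality by using centres of positive dimension through the bad points goes back to Brodmann \cite{Bro}.

2) The uniform annihilators in Proposition~\ref{prop:choice} are modelled on those of Schenzel \cite{Sch}. The tubes in \S\ref{sect:tube} are dilatations of the kind used in N\'eron's smoothening process. The appendix proves a weak projective variant of Flenner's local Bertini theorem \cite{Fle}.

3) The noetherian induction in \S\ref{sect:global} is the one used in \cite{Ces,Tem}, and goes back to \cite[\S7.9]{EGA}.

\section{Notation}

We abbreviate Cohen--Macaulay to CM. Except in \S\ref{sect:global}, we fix a complete noetherian local ring $(A,\fm)$. For a projective $A$-scheme $X$ we write

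\medskip
\begin{tabular}{l|l}
$D$ & the closed fibre $V(\fm\calO_X)$;\\
$X^\circ$ & the complement $X-D$;\\
$t$ & a local generator of $\fm\calO_X$, when this ideal is invertible;\\
$(y_1,\dots,y_i)$ & the ideal sheaf generated by sections $y_1,\dots,y_i$ of line bundles.
\end{tabular}
\medskip

\noindent Pullbacks of sections and ideals keep their names, and line bundles are trivialised in local arguments.

All closed points of $X$ lie in $D$. Since $A$ is universally catenary, the dimension formula gives $\dim\calO_{X,x}+\dim\overline{\{x\}}=\dim X$ for all $x$ whenever $X$ is equidimensional. Since $A$ is excellent, reduced $A$-schemes of finite type have finite normalisation. For standard facts on depth and local duality we refer to \cite{BH}.

A blow-up is \emph{$U$-admissible} if its centre is disjoint from the open set $U$. On a noetherian scheme, a composite of $U$-admissible blow-ups is a $U$-admissible blow-up \cite[Tag 080B]{SP}.

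\section{Kawasaki's theorem and models}

\subsection{}
For a finite module $M$ over a noetherian local ring $(R,\mathfrak n)$, put
\[\fa(M)=\prod_{j<\dim M}\Ann_R H^j_{\mathfrak n}(M).\]
Thus $\fa(M)=R$ if and only if $M$ is CM. The \emph{strict transform} of $M$ on $\Bl_I\Spec R$ is the pullback of $M$ modulo the sections supported over $V(I)$.

\begin{theorem}[{Kawasaki \cite[Theorem 4.1]{Kaw}; see also \cite[\S3]{Ces}}]\label{th:Kaw}
Let $(R,\mathfrak n)$ be a quotient of a regular local ring, and let $M$ be a finite $R$-module with equidimensional support. Let $x_1,\dots,x_s\in\mathfrak n$, and put $M_i=M/(x_1,\dots,x_i)M$. Suppose that $M_s$ is CM, and that for $0\leq i<s$
\[\dim M_{i+1}=\dim M_i-1,\qquad x_{i+1}\in\fa(M_i).\]
Then the strict transform of $M$ on the blow-up of \eqref{eq:product} is CM.
\end{theorem}

We also need the annihilators as ideal sheaves.

\begin{lemma}\label{lm:ann}
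Let $G$ be a coherent sheaf on a projective $A$-scheme $X$. There are coherent ideals $\fa_j(G)\subset\calO_X$, $j\geq0$, with the following properties.
\begin{itemize}
\item[(1)] For a closed point $x$, we have $\fa_j(G)_x=\Ann H^j_x(G)$.
\item[(2)] We have $\dim V(\fa_j(G))\leq j$. The inequality is strict if no associated point of $G$ has closure of dimension $j$.
\item[(3)] Suppose that $G|_{X^\circ}$ is CM, and that the closures in $X$ of its associated points all have dimension $e$. Then $V(\fa_j(G))\subset D$ for $j\neq e$.
\end{itemize}
\end{lemma}
\begin{proof}
Embed $X$ in a projective space $P$ over a complete regular local ring surjecting onto $A$, and put $n=\dim P$. Let $\fa_j(G)$ be the annihilator of $\mathcal Ext^{n-j}_P(G,\calO_P)$. Local duality gives (1). At a point of codimension less than $n-j$ in $P$ this sheaf vanishes. At a point of codimension $n-j$ it is nonzero only if the point is associated to $G$. This gives (2). Finally, a CM module of codimension $c$ over a regular local ring has only one nonzero $\operatorname{Ext}$ into the ring, in degree $c$. This gives (3).
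\end{proof}

\subsection{}
Let $t$ be a nonzerodivisor in a noetherian ring $R$. We call $R$ \emph{$t$-normal} if it is integrally closed in $R[1/t]$.

\begin{lemma}\label{lm:tnormal}
The ring $R$ is $t$-normal if and only if $R_\fp$ is a discrete valuation ring for every associated prime $\fp$ of $R/t$.
\end{lemma}
\begin{proof}
Suppose that $R$ is $t$-normal, and localise at $\fp$. There is $z\in t^{-1}R$ with $z\notin R$ and $z\fp\subset R$. As $z$ is not integral over $R$, we have $z\fp\not\subset\fp$. Hence $z\fp=R$, so $\fp$ is generated by a nonzerodivisor and $R$ is a discrete valuation ring.

Conversely, let $r/t^m$ be integral over $R$. Then $r\in t^mR_\fp$ for every associated prime $\fp$ of $R/t$. These are also the associated primes of $R/t^m$, so $r\in t^mR$.
\end{proof}

\begin{definition}
A \emph{model} is a reduced equidimensional projective $A$-scheme $X$ on which $\fm\calO_X$ is invertible. Its \emph{$t$-normalisation} $\nu\colon X^\nu\to X$ is the relative spectrum of the integral closure of $\calO_X$ in $\calO_X[1/t]$. For an ideal $\fa$ with nowhere dense zero set, put $\Bl^\nu_\fa X=(\Bl_\fa X)^\nu$.
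\end{definition}

The schemes $X^\nu$ and $\Bl_\fa X$ are models of the same dimension as $X$. The morphism $\nu$ is finite and is an isomorphism over $X^\circ$. It is the $X^\circ$-admissible blow-up of the ideal $\fm^m\nu_*\calO_{X^\nu}\subset\calO_X$ for $m\gg0$. If $X^\circ$ is normal, so is $X^\nu$. Integral closure commutes with smooth base change. A finite morphism of models that is an isomorphism off $D$ induces an isomorphism of $t$-normalisations. Consequently
\begin{equation}\label{eq:compose}
\Bl^\nu_{\fa\fb}X=\Bl^\nu_\fb(\Bl_\fa X)=\Bl^\nu_\fb(\Bl^\nu_\fa X).
\end{equation}

\section{Normalised blow-ups of flags}\label{sect:flags}

Throughout this section, $X$ is a model of dimension $d$ such that $X^\circ$ is CM.

\subsection{}
\begin{definition}\label{def:flag}
A \emph{flag} of length $r$ on $X$, where $0\leq r\leq d-1$, is a sequence of sections $y_1,\dots,y_r$ of line bundles $L_1,\dots,L_r$ such that for every $i\leq r$:
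\begin{itemize}
\item[(F1)] $\dim\bigl(D\cap V(y_1,\dots,y_i)\bigr)\leq d-1-i$;
\item[(F2)] the scheme $X_i^\circ=X^\circ\cap V(y_1,\dots,y_i)$ is reduced.
\end{itemize}
\end{definition}

Every irreducible component of $V(y_1,\dots,y_i)$ meets $D$ and has dimension at least $d-i$. By (F1), it has dimension exactly $d-i$ and does not lie in $D$. Hence $D\cap V(y_1,\dots,y_i)$ has pure dimension $d-1-i$, and $y_1,\dots,y_i$ is a regular sequence at the points of $X^\circ_i$. In particular, $X_i^\circ$ is CM.

Let $X_i$ be the $t$-normalisation of the closure of $X_i^\circ$ in $X$. It is a model of dimension $d-i$, and there are finite morphisms $X_r\to\dots\to X_0=X^\nu$.

\begin{definition}
The flag is \emph{good} if for every $0\leq k\leq r$ the scheme
\[B_k=\Bl^\nu_{I_{k+1}\cdots I_r}X_k,\qquad\text{where } I_j=(y_{k+1},\dots,y_j)\subset\calO_{X_k},\]
is CM. Here $B_r=X_r$.
\end{definition}

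The main result of the section is the following.

\begin{theorem}\label{th:flag}
If $X$ is integral, then it has a good flag of length $d-1$.
\end{theorem}
\begin{proof}
Combine Propositions~\ref{prop:criterion} and~\ref{prop:choice} below.
\end{proof}

\subsection{}
Fix a flag and an index $k<r$. For $k<j\leq r$ put $W_j=\Bl_{I_{k+1}\cdots I_j}X_k$, and let $e_j$ be a local generator of $I_j\calO_{W_j}$. Thus $B_k=W_r^\nu$.

\begin{lemma}\label{lm:tower}
\begin{itemize}
\item[(1)] The scheme $W_j$ is a closed subscheme of a smooth projective $X_k$-scheme $T_j$ of relative dimension $j-k-1$, and
\[W_j^\circ\cap V(e_j)=T_j\times_{X_k}X_j^\circ.\]
For $j<r$, the sequence $e_j,y_{j+1}$ is regular at its zeros on $W_j^\circ$.
\item[(2)] The preimage of $D\cap V(y_{k+1})$ in $W_r$ has dimension at most $d-k-2$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We construct $T_j$ together with a line bundle $M_j$ whose restriction to $W_j$ is $I_j\calO_{W_j}$. Start with $T_{k+1}=W_{k+1}=X_k$ and $M_{k+1}=L_{k+1}^{-1}$. The scheme $W_{j+1}$ is the blow-up of $(e_j,y_{j+1})$ on $W_j$. It therefore embeds in the $\PP^1$-bundle $T_{j+1}=\PP(M_j\oplus L_{j+1}^{-1})$ over $T_j$, and we take $M_{j+1}=\calO(1)$.

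The section $y_{j+1}$ is a nonzerodivisor on $X_j^\circ$, hence by flatness on $T_j\times_{X_k}X_j^\circ$. So $e_j,y_{j+1}$ is regular off $D$. There the exceptional divisor is the whole $\PP^1$-bundle over $T_j\times_{X_k}X_{j+1}^\circ$, which is the required equality for $j+1$.

(2) Let $Z_j$ be the subset of $D$ where $y_{k+1},\dots,y_j$ vanish and, if $j<r$, the section $y_{j+1}$ does not. Near $Z_j$ we have $W_r=W_j$. By (F1) and (1), the preimage of $Z_j$ has dimension at most $(d-1-j)+(j-k-1)=d-k-2$.
\end{proof}

\subsection{}
For $0\leq i\leq d-2$, consider the following condition on $y_{i+1}$.
\begin{itemize}
\item[$(\ast_i)$] There is $m_0$ such that for all $m\geq m_0$, all $k\leq i$, and all closed points $x\in X_k$ at which $y_{k+1},\dots,y_i$ vanish,
\[y_{i+1}\in\fa\bigl(\calO_{X_k,x}/(t^m,y_{k+1},\dots,y_i)\bigr).\]
\end{itemize}

\begin{proposition}\label{prop:criterion}
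A flag of length $r=d-1$ that satisfies $(\ast_i)$ for all $i\leq d-2$ is good.
\end{proposition}
\begin{proof}
The scheme $B_r=X_r$ is reduced of dimension one, so it is CM. Fix $k<r$, and write $W=W_r$, $n=d-k=\dim W$ and $y=y_{k+1}$. The centre of $W\to X_k$ has support $V(y)$. By Lemma~\ref{lm:tower}(2), $y$ vanishes on no irreducible component of the closed fibre of $W$ or of $W^\nu$, since these components have dimension $n-1$.

Let $\calH_m$ be the quotient of $t^{-m}\calO_W/\calO_W$ by its $y$-power torsion. Locally on $X_k$, this is the strict transform of $\calO_{X_k}/t^m$. Its support is the whole closed fibre of $W$.

We claim that $\calH_m$ is CM for $m\gg0$. Let $x\in X_k$ be a closed point, and let $s$ with $k\leq s\leq r$ be maximal such that $y_{k+1},\dots,y_s$ vanish at $x$. Near $x$ we have blown up $I_{k+1}\cdots I_s$. Put $M=\calO_{X_k,x}/t^m$. Its support is equidimensional, and $M/(y_{k+1},\dots,y_i)M$ has dimension $d-1-i$ for $k\leq i\leq s$.

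The last quotient $M/(y_{k+1},\dots,y_s)M$ is CM. Indeed, if $s=r$, it has dimension zero. If $s<r$, its ideal $\fa$ contains the unit $y_{s+1}$ by $(\ast_s)$. The conditions $(\ast_i)$ for $k\leq i<s$ supply the remaining hypotheses of Theorem~\ref{th:Kaw}, and the claim follows.

Put $\calH=\varinjlim\calH_m$. This is the quotient of $\calO_W[1/t]/\calO_W$ by its $y$-power torsion. We show that the sequence
\begin{equation}\label{eq:hull}
0\to\nu_*\calO_{W^\nu}\to\calO_W[1/t]\to\calH\to0
\end{equation}
is exact. Off $V(y)$ the scheme $W$ equals the $t$-normal scheme $X_k$, so $\nu_*\calO_{W^\nu}/\calO_W$ is $y$-power torsion. On the other hand, by Lemma~\ref{lm:tnormal} the closed fibre of $W^\nu$ has no embedded points. Hence $y$ is a nonzerodivisor on $\calO_{W^\nu}/t$, and so on $\calO_W[1/t]/\nu_*\calO_{W^\nu}$. This proves exactness.

Let $w\in W$ be a closed point. All the groups $H^j_w(\calO_W[1/t])$ vanish, because $t$ vanishes at $w$. Local cohomology commutes with filtered colimits, so the claim gives $H^j_w(\calH)=0$ for $j<n-1$. By \eqref{eq:hull}, $H^j_w(\nu_*\calO_{W^\nu})=0$ for $j<n$. Thus $B_k=W^\nu$ is CM at its closed points, and therefore everywhere.
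\end{proof}

\begin{proposition}\label{prop:choice}
If $X$ is integral, then it has a flag of length $d-1$ that satisfies $(\ast_i)$ for all $i\leq d-2$.
\end{proposition}
\begin{proof}
We choose the sections successively. We also arrange that the generic points of each $X_i^\circ$ have the same residue characteristic as the generic point of $X$. Suppose that a flag $y_1,\dots,y_i$ has been chosen, with $i\leq d-2$. Put $\delta=d-1-i\geq1$.

For $k\leq i$, let $G_k$ be the direct image on $X$ of $\calO_{X_k}/(y_{k+1},\dots,y_i)$. Let $N_k\subset G_k$ be its $t$-power torsion, and put $G_k'=G_k/N_k$. Define
\[\fc=\prod_{k\leq i}\ \prod_{j<\delta}\fa_j(N_k)\,\fa_j(G_k')\,\fa_{j+1}(G_k').\]
The restriction of $G'_k$ to $X^\circ$ is the CM sheaf $\calO_{X_i^\circ}$, and $G_k'$ has no associated points in $D$. So the closures of its associated points all have dimension $\delta+1$. Lemma~\ref{lm:ann} now gives
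\begin{equation}\label{eq:small}
V(\fc)\subset D,\qquad \dim V(\fc)\leq\delta-1.
\end{equation}

Choose $m_0\geq1$ such that $t^{m_0}$ kills every $N_k$. For $m\geq m_0$ there are, locally, exact sequences
\[0\to N_k\to G_k/t^m\to G_k'/t^m\to0,\qquad 0\to G_k'\xrightarrow{t^m}G_k'\to G_k'/t^m\to0.\]
They show that $\fa_j(N_k)\fa_j(G'_k)\fa_{j+1}(G'_k)$ annihilates $H^j_x(G_k/t^m)$ at every closed point $x\in X$, for every $m\geq m_0$. This group is the direct sum of the $j$-th local cohomology groups of the rings $\calO_{X_k,x'}/(t^m,y_{k+1},\dots,y_i)$, over the points $x'$ above $x$. The nonzero rings among these have dimension $\delta$. Hence every section of a twist of $\fc$ satisfies $(\ast_i)$.

The irreducible components of $D\cap V(y_1,\dots,y_i)$ have dimension $\delta$, so by \eqref{eq:small} none of them lies in $V(\fc)$. By homogeneous prime avoidance, there are a very ample line bundle $L$ and a section $y\in H^0(X,\fc L)$ vanishing on none of them.

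By \eqref{eq:small} again, $\fm^q\calO_X\subset\fc$ for some $q\geq1$. Every element of $y+\fm^qH^0(X,L)$ is then a section of $\fc L$ that agrees with $y$ on $D$. So it satisfies $(\ast_i)$ and (F1), and it cuts out a CM subscheme of $X_i^\circ$. Apply Lemma~\ref{lm:Bertini} to the closure of $X_i^\circ$, which has dimension $\delta+1\geq2$. It provides such an element $y_{i+1}$ for which this subscheme is generically reduced, with generic points of the required characteristic. A generically reduced CM scheme is reduced, so (F2) holds.
\end{proof}

\section{Tube theorem}\label{sect:tube}

In this section we compute the $t$-normalised blow-up of an ideal $(a_1,\dots,a_c,t^N)$ for large $N$. Let $R$ be a reduced $A$-algebra of finite type, let $t\in R$ be a nonzerodivisor, and let $a_1,\dots,a_c\in R$. We assume the following.
\begin{itemize}
\item[(T1)] The sequence $a=(a_1,\dots,a_c)$ is regular at its zeros on $\Spec R[1/t]$, and $R[1/t]/(a)$ is reduced.
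\item[(T2)] The integral closure $S$ of $R$ in $R[1/t]/(a)$ is CM.
\end{itemize}
The ring $S$ is $t$-normal and finite over $R$. Choose $s_1=1,s_2,\dots,s_l\in R[1/t]$ lifting generators of the $R$-module $S$, and put
\[u_i=a_i/t^N,\qquad R_N=R[u_1,\dots,u_c,s_1,\dots,s_l]\subset R[1/t].\]

\begin{theorem}\label{th:tube}
The following holds for all $N\gg0$.
\begin{itemize}
\item[(1)] The ring $R_N$ is finite over $R[u]$, and it is CM and $t$-normal at every point of $V(u)$. Hence the $t$-normalisation of $R[u]$ is CM along $V(u)$.
\item[(2)] Suppose in addition that $c=1$, that $R$ is CM and $t$-normal, and that $t$ is a nonzerodivisor on $R/a$. Then the $t$-normalisation of the blow-up of $(a,t^N)$ is CM.
\end{itemize}
\end{theorem}
\begin{proof}
(1) Choose a finite presentation of the $R$-module $S$ on the given generators, and a multiplication table for them. Their lifts are finitely many elements
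\begin{equation}\label{eq:relations}
\sum_h r_hs_h,\qquad s_is_j-\sum_h r_{ijh}s_h\qquad(r_h,\ r_{ijh}\in R)
\end{equation}
of $(a)R[1/t]$. For $N\gg0$ they all lie in $\sum_iu_iR$. Then $R_N=\sum_hs_hR[u]$, and the natural surjection $R_N/(u)\to S$ is an isomorphism.

The resulting surjection $S[U_1,\dots,U_c]\to\gr_{(u)}R_N$ becomes an isomorphism after inverting $t$, by (T1). Its source has no $t$-torsion, so it is an isomorphism. Thus $u$ is a regular sequence at each point of $V(u)$, and $R_N$ is CM there by (T2).

Let $O$ be the local ring of $R_N$ at such a point, and let $\fp$ be an associated prime of $O/t$. It has height one. A prime $\mathfrak q$ minimal over $\fp+(u)$ has height at most $c+1$, because $O$ is CM. So $O_{\mathfrak q}/(u)$ is a local ring of $S$ of dimension at most one, whose maximal ideal contains the nonzerodivisor $t$. By Lemma~\ref{lm:tnormal} it is a discrete valuation ring. Therefore $O_{\mathfrak q}$ is regular, and so is $O_\fp$. By Lemma~\ref{lm:tnormal} again, $O$ is $t$-normal.

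(2) The ring $\overline R=R/a$ is a CM subring of $S$, and $\overline R[1/t]=S[1/t]$. For $N\gg0$ all the $t^Ns_h$ lie in $R$. Put
\[Q=(a,t^N),\qquad J=(a,t^Ns_1,\dots,t^Ns_l).\]
Then $Q\subset J$ and $J/aR=t^NS$. Multiplying the second kind of element in \eqref{eq:relations} by $t^{2N}$ shows that
\begin{equation}\label{eq:reduction}
J^2=QJ.
\end{equation}
Hence $Y=\Bl_J\Spec R$ is finite over $\Bl_Q\Spec R$, and the two agree off $V(t)$. It suffices to prove that $Y$ is CM and $t$-normal.

For the first property, localise $R$ at a prime containing $Q$, and let $n=\dim R$. The ring $\overline R$ is equidimensional and universally catenary, and $S$ is a finite birational extension of it. So all maximal ideals of $S$ have height $n-1$, and both $S$ and $\overline R$ have depth $n-1$ over $R$. It follows that
\[R/J=\overline R/t^NS\qquad\text{and}\qquad J/Q\cong S/\overline R\]
have depth at least $n-2$.

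By \eqref{eq:reduction}, $Q\cap J^m=QJ^{m-1}$ for all $m\geq1$. The Valabrega--Valla criterion \cite{VV} says that, under this condition, the degree one classes of the regular sequence $a,t^N$ form a regular sequence in $\gr_JR$. The quotient by these classes is $R/J\oplus J/Q$. So the $n$-dimensional ring $\gr_JR$ has depth $n$ at its homogeneous maximal ideal, and is CM. Thus the exceptional Cartier divisor of $Y$ is CM, and so $Y$ is CM along it. Its complement is open in $\Spec R$, so $Y$ is CM.

We return to the unlocalised ring. By Lemma~\ref{lm:tnormal}, it remains to check $t$-normality at each generic point $\eta$ of $V(t)\subset Y$. If $\eta$ does not lie over $V(Q)$, this holds because $R$ is $t$-normal. Otherwise, the dimension formula shows that the image of $\eta$ in $\Bl_Q\Spec R$ has codimension one. It is therefore the generic point of $\PP^1\times Z$ for some irreducible component $Z$ of $V(Q)$. The closure of $\eta$ surjects onto $\PP^1\times Z$, so it meets the locus $u=0$ in the chart $\Spec R[J/t^N]=\Spec R_N$. By (1), $Y$ is $t$-normal along that locus, and hence at $\eta$.
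\end{proof}

\section{The theorem over a complete local ring}\label{sect:local}

The blow-up $B_0\to X$ of a good flag modifies $X^\circ$. We now use the tube theorem to move the modification into the closed fibre.

\begin{proposition}\label{prop:shorten}
Let $X$ be a model with $X^\circ$ CM, and let $y_1,\dots,y_r$ be a good flag on $X$ with $r\geq1$. For $N\gg0$, the blow-up $X'$ of the ideal $\fb=(y_1,\dots,y_r)+\fm^N\calO_X$ has a good flag of length $r-1$.
\end{proposition}
\begin{proof}
The scheme $X'$ is a model of dimension $d=\dim X$, and $X'^\circ=X^\circ$. The surjection
\[L_1^{-1}\oplus\dots\oplus L_r^{-1}\oplus\calO(-ND)\to\fb\]
embeds $X'$ in a $\PP^r$-bundle over $X$. Let $y_i'\in H^0(X',L_i\otimes\calO(1))$ be the $i$-th homogeneous coordinate. Locally $y_i'=y_i/g$, where $g$ generates $\fb\calO_{X'}$. We show that $y_1',\dots,y'_{r-1}$ is a good flag.

Condition (F2) is unchanged, and so is (F1) away from $V(\fb)$. Over $V(\fb)$, the sections $y_1',\dots,y_i'$ cut out a subset of a $\PP^{r-i}$-bundle. Its dimension is at most $(d-1-r)+(r-i)=d-1-i$. So (F1) holds.

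Fix $k\leq r-1$, and use the notation of Lemma~\ref{lm:tower}. Put $W=W_{r-1}$ and $T=T_{r-1}$ if $k<r-1$, and $W=T=X_k$ if $k=r-1$. The $k$-th member of the new flag is $X_k'=\Bl^\nu_\fb X_k$, and $\fb\calO_{X_k}=I_r+(t^N)$. On $X'_k$, the ideal $(y'_{k+1},\dots,y_j')$ differs from $I_j$ by an invertible factor. By \eqref{eq:compose}, the scheme that we must prove to be CM is
\[B_k'=\Bl^\nu_{I_r+(t^N)}W,\qquad\text{while}\qquad B_k=\Bl^\nu_{I_r}W.\]

On $W$, the ideal $I_r$ is locally generated by $a=(e_{r-1},y_r)$, or by $a=(y_r)$ if $k=r-1$. Let $C\subset B_k'$ be the closed set on which the homogeneous coordinates corresponding to $a$ vanish. It is the locus $a/t^N=0$ in the chart where $t^N$ generates $I_r+(t^N)$.

\emph{Points of $C$.} By Lemma~\ref{lm:tower}(1), the sequence $a$ is regular on $W^\circ$, with reduced zero scheme $T\times_{X_k}X_r^\circ$. Since $T\to X_k$ is smooth, the $t$-normalisation of the closure of this scheme is $T\times_{X_k}X_r$. It is CM because $X_r=B_r$ is CM. Thus (T1) and (T2) hold on the members of a finite affine cover of $W$. By Theorem~\ref{th:tube}(1), $B_k'$ is CM along $C$ for $N\gg0$.

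\emph{Points outside $C$.} By \eqref{eq:compose},
\[B'':=\Bl^\nu_{I_r}B_k'=\Bl^\nu_{(e_r,t^N)}B_k.\]
Outside $C$, one of the entries of $a$ locally generates $I_r+(t^N)$, so $I_r$ is invertible there. Hence $B''\to B_k'$ is an isomorphism over $B'_k-C$, and it suffices to prove that $B''$ is CM.

The scheme $B_k$ is $t$-normal, and it is CM because the flag is good. Its Cartier divisor $V(e_r)$ is therefore CM. By Lemma~\ref{lm:tower}(2) this divisor has no irreducible component in $D$, so $t$ is a nonzerodivisor on it. By Lemma~\ref{lm:tower}(1) it is reduced off $D$, and its $t$-normalisation is the CM scheme $T_r\times_{X_k}X_r$. Theorem~\ref{th:tube}(2), applied on a finite affine cover of $B_k$, shows that $B''$ is CM for $N\gg0$.

Only finitely many indices $k$ occur, so one $N$ works for all of them.
\end{proof}

\begin{theorem}\label{th:local}
Let $X$ be a reduced projective $A$-scheme such that $X^\circ$ is dense, normal and CM. Then some $X^\circ$-admissible blow-up of $X$ is normal and CM.
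\end{theorem}
\begin{proof}
Blow up $\fm\calO_X$ and take the integral closure of the structure sheaf in $\calO[1/t]$. Both steps are $X^\circ$-admissible blow-ups, and the result is normal. Treating its connected components separately, we may assume that $X$ is an integral model, of dimension $d$.

Theorem~\ref{th:flag} gives a good flag of length $d-1$. Applying Proposition~\ref{prop:shorten} a total of $d-1$ times, we obtain an $X^\circ$-admissible blow-up $Y\to X$ with a good flag of length zero. By definition, this means that $Y^\nu$ is CM. It is normal because $Y^\circ=X^\circ$ is normal. Finally, $Y^\nu\to Y$ is again an $X^\circ$-admissible blow-up.
\end{proof}

\section{The global theorem}\label{sect:global}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The open set $U$ is dense because $X$ is reduced. For a $U$-admissible blow-up $Y\to X$, let $F(Y)\subset X$ be the image of the set of points at which $Y$ is not both normal and CM. By \S\ref{sect:conditions}(2) and properness, $F(Y)$ is a closed subset of $X-U$. Choose $Y$ with $F(Y)$ minimal. We show that $F(Y)$ is empty.

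Otherwise, let $x$ be a generic point of $F(Y)$. Put $A=\widehat\calO_{X,x}$ and $Y_A=Y\times_X\Spec A$. The morphism $Y_A\to Y$ is regular by \S\ref{sect:conditions}(1), so $Y_A$ is reduced. No proper generisation of $x$ lies in $F(Y)$, so $Y_A^\circ$ is normal and CM. It is dense in $Y_A$, because by flatness the generic points of $Y_A$ lie over $U$. Theorem~\ref{th:local} gives a closed subscheme $Z_A\subset Y_A$, supported in the closed fibre, whose blow-up is normal and CM.

For some $m$, the subscheme $Z_A$ lies in
\[Y\times_X\Spec(A/\fm^m)=Y\times_X\Spec(\calO_{X,x}/\fm_x^m).\]
It is thus a closed subscheme of $Y\times_X\Spec\calO_{X,x}$. Let $Z'\subset Y$ be its scheme-theoretic image. Then $Z'$ lies over $\overline{\{x\}}\subset F(Y)$, and its base change to $A$ is $Z_A$.

The scheme $Y'=\Bl_{Z'}Y$ is a $U$-admissible blow-up of $X$, and $F(Y')\subset F(Y)$. Blowing up commutes with flat base change, and both normality and the CM property descend along faithfully flat morphisms. Hence $x\notin F(Y')$. This contradicts the minimality of $F(Y)$.
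\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comp}]
By Nagata's compactification theorem, $V$ is a dense open subscheme of a reduced proper $S$-scheme. After blowing up the complement, we may assume that it is an effective Cartier divisor. Now apply Theorem~\ref{th:main}. The blow-up does not change $V$, and the pullback of the divisor is again an effective Cartier divisor.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:val}]
Let $O$ be the valuation ring, and let $R_0\subset O$ be an $R$-subalgebra of finite type. Let $Y\to\Spec R_0$ be the blow-up given by Theorem~\ref{th:main}. By the valuative criterion of properness, $\Spec O\to\Spec R_0$ lifts to $Y$. The lift factors through any affine neighbourhood $\Spec R_1$ of the image of the closed point. Then $R_0\subset R_1\subset O$, and $R_1$ is normal, CM and of finite type over $R$.
\end{proof}

\appendix
\section{Generically reduced hypersurface sections}

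\begin{lemma}\label{lm:Bertini}
Let $X$ be a projective $A$-scheme with a very ample line bundle $L$. Let $V\subset X$ be a reduced closed subscheme whose irreducible components have dimension at least two, do not lie in $D$, and have function fields of the same characteristic $p\geq0$. Let $y\in H^0(X,L)$, and let $\Gamma=\fm^qH^0(X,L)$ with $q\geq1$.

Then there is $y'\in y+\Gamma$, vanishing on no irreducible component of $V$, such that the local rings of $V^\circ\cap V(y')$ at its generic points are fields of characteristic $p$.
\end{lemma}
\begin{proof}
We use Neumann's lemma \cite{Neu}: a group is not a finite union of cosets of subgroups of infinite index.

For $P\in V^\circ$, the sections in $\Gamma$ vanishing at $P$ form a subgroup of infinite index. Indeed, let $\fp\neq\fm$ be the image of $P$ in $\Spec A$. The image of $\Gamma$ in the fibre of $L$ at $P$ is a nonzero torsion-free module over the infinite domain $A/\fp$.

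Let $\Sigma_0$ be the set of codimension one points of $V^\circ$ whose residue characteristic is not $p$. It is empty unless $p=0$ and $A/\fm$ has characteristic $\ell>0$. In that case it consists of generic points of $V^\circ\cap V(\ell)$, so it is finite. After changing $y$ by an element of $\Gamma$, we may assume that $y$ vanishes neither at a point of $\Sigma_0$ nor at a generic point of $V$.

\emph{Derivations.} In each irreducible component of $V^\circ$, choose a nonempty regular affine open subset $\Spec R_\alpha$ that misses the other components and on which $y$ is invertible. After shrinking it, $R_\alpha$ has a nonzero derivation $\partial_\alpha\colon R_\alpha\to R_\alpha$, for the following reasons.

If $p=0$, Cohen's structure theorem shows that $R_\alpha$ is of finite type over a subring $\Lambda[[T_1,\dots,T_s]]$, where $\Lambda$ is a field or a Cohen ring. Its fraction field is finite over that of $\Lambda[[T_1,\dots,T_s]][T_{s+1},\dots,T_n]$, and $n\geq1$ by the assumption on dimensions. We extend $\partial/\partial T_n$ to this field and invert a common denominator of its values on generators of $R_\alpha$.

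If $p>0$, the fraction field has a nontrivial discrete valuation, so some $f\in R_\alpha$ is not a $p$-th power in it. For a domain of characteristic $p$ and of finite type over a complete noetherian local ring, such an $f$ has nonzero image under some derivation of the domain \cite[Tag 07PH]{SP}.

The kernel of the homomorphism $\Gamma\to R_\alpha$, $g\mapsto\partial_\alpha(g/y)$, has infinite index. Indeed, the homomorphism is nonzero, because ratios of elements of $\Gamma$ generate the fraction field of $R_\alpha$. Its image is torsion-free if $p=0$, and is stable under multiplication by $p$-th powers of elements of $A$ if $p>0$. In both cases the image is infinite.

\emph{A pencil.} Let $\Sigma_1$ be the finite set of codimension one points of $V^\circ$ outside the open sets $\Spec R_\alpha$. By Neumann's lemma there is $g\in\Gamma$ that vanishes at no point of $\Sigma_1$ and has $\partial_\alpha(g/y)\neq0$ for all $\alpha$. Let $\Sigma$ be the finite set consisting of $\Sigma_0$, $\Sigma_1$, the generic points of $V$, and the codimension one zeros of the functions $\partial_\alpha(g/y)$. The sections $y$ and $g$ have no common zero in $\Sigma$.

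We choose $\lambda\in A$, killed by all the $\partial_\alpha$, such that $y'=y+\lambda g$ vanishes at no point of $\Sigma$. If $p=0$, we take an integer, divisible by $\ell$ when $\Sigma_0$ is nonempty. Then $y'$ agrees with $y$ on $\Sigma_0$, and each other point of $\Sigma$ excludes at most one integer. If $p>0$, prime avoidance gives $b\in\fm$ vanishing at no point of $\Sigma$. At each such point the elements $b^{pj}$, $j\geq1$, have distinct values. So all but finitely many of them will do.

Let $P$ be a generic point of $V^\circ\cap V(y')$. It has codimension one and is not in $\Sigma$. Hence it has residue characteristic $p$ and lies in some $\Spec R_\alpha$, where the hypersurface has equation $1+\lambda g/y$. In particular, $\lambda$ is a unit at $P$. The derivative $\lambda\,\partial_\alpha(g/y)$ of the equation is then a unit at $P$. So the equation is a uniformiser of the discrete valuation ring $\calO_{V,P}$.
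\end{proof}

\end{document}
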